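\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\numberwithin{equation}{section}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Nm}{\mathrm N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}

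\title[Cancellation in quadratic Hecke sums]{Cancellation in quadratic Hecke sums and equidistribution of restricted Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nelson deduced holomorphic mass equidistribution on compact arithmetic surfaces from a conjecture on sums of length $k$ of weight $k$ Hecke eigenvalues along irreducible quadratic polynomials. We show that these sums cancel for every eigenform. We prove the conjecture outside a set of eigenforms with only $(\log T)^{O(1)}$ members of weight at most $T$. We also extend Nelson's twisted Holowinsky--Soundararajan theorem from base change lifts to all non-dihedral Hilbert eigenforms of full level, and from cusp forms to arbitrary smooth test functions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
Fix a squarefree integer $d\geq1$. Let $\varphi$ be a holomorphic newform of weight $k$ on $\Gamma_0(d)$, with normalized Hecke eigenvalues $\lambda(n)$ and automorphic representation $\pi$. By the Jacquet--Langlands correspondence, this covers the eigenforms on any Shimura curve attached to a maximal order.

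Let $Q(x)=ax^2+bx+c$ be an irreducible quadratic polynomial with $Q(\Z)\subseteq\Z$, and put $\|Q\|=\max(|a|,|b|,|c|)$. Let $f\in C^\infty(\R_+^\times)$ satisfy
\[
|(y\partial_y)^jf(y)|\leq c_N(y+1/y)^{-N}\qquad(0\leq j\leq N)
\]
for a fixed sequence of constants $c_N$. Implied constants may depend on $d$, on this sequence and on $\eps$. We study
\[
S(\varphi,Q,f)=\sum_{n\geq1}\lambda(|Q(n)|)f(n/k).
\]

\begin{conjecture}[Nelson {\cite[Conj.~1.6]{Ne}}]\label{conj}
For some $A$ one has
\begin{equation}\label{ratio}
\frac{S(\varphi,Q,f)}{\|Q\|^A\,k\,L(\ad\pi,1)}\longrightarrow0\qquad(k\to\infty),
\end{equation}
uniformly in $Q$ and $f$.
\end{conjecture}

The first main theorem of \cite{Ne} says that this conjecture implies mass equidistribution on compact arithmetic surfaces. Nelson bounds the ratio \eqref{ratio} by $(\log k)^{1/2+\eps}$, using a sieve that ignores the signs of the summands. For a \emph{fixed} form, cancellation in long sums was proved by Blomer \cite{Bl}, Templier--Tsimerman \cite{TT} and Kuan--Lowry-Duda--Walker \cite{KLW}. Creech \cite{Cr} obtained square-root cancellation on average over all forms with weight in a short interval. None of these results detects cancellation in $S(\varphi,Q,f)$ for each individual form.

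\subsection{Results}

\begin{theoremA}
There is an absolute constant $A$ for which the following hold.
\begin{enumerate}
\item[(i)] For every $\varphi$, $Q$ and $f$,
\[
S(\varphi,Q,f)\ll\|Q\|^A\,k\,(\log k)^{-1/2+\eps}.
\]
\item[(ii)] Let $T\geq4$ and $R\geq1$. All but $O(R^A)$ of the newforms with $\sqrt T<k\leq T$ satisfy
\[
S(\varphi,Q,f)\ll\|Q\|^A\,k/R
\]
simultaneously for all $Q$ and $f$.
\end{enumerate}
\end{theoremA}

There are $\asymp T^2$ newforms in the range of (ii), while the bound on the number of exceptions does not involve $T$.

\begin{corollary}\label{cor}
For a suitable absolute $A$:
\begin{enumerate}
\item[(i)] The ratio \eqref{ratio} is $O(1/\log k)$ outside a set of newforms that has $O((\log T)^A)$ members of weight at most $T$.
\item[(ii)] For any $\delta>0$, the limit \eqref{ratio} holds along the forms with $L(\ad\pi,1)\geq(\log k)^{-1/2+\delta}$.
\item[(iii)] For every form, the ratio \eqref{ratio} is $O((\log k)^{3/8+\eps})$.
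\end{enumerate}
\end{corollary}

Nelson bounds central $L$-values in terms of quadratic sums. We obtain Theorem A from an inequality in the opposite direction. Let $\sigma$ range over the cuspidal automorphic representations of $\PGL_2(\A)$ and the sums $\chi\boxplus\chi^{-1}$ with $\chi$ a unitary Hecke character. Write $C(\sigma)$ for the analytic conductor. For an automorphic representation $\tau$, put
\[
\cE_B(\tau)=\sup_\sigma\frac{|L(\tau\times\sigma,1/2)|}{k\,C(\sigma)^B}.
\]

\begin{theorem}\label{crit}
For each $B\geq0$ there is an $A$ such that
\[
k^{-1}S(\varphi,Q,f)\ll_B\|Q\|^A\bigl(\cE_B(\ad\pi)^{1/2}+k^{-1/4}\bigr).
\]
\end{theorem}

\subsection{What remains of the conjecture}
We do not prove Conjecture \ref{conj} in full, because we cannot show that the exceptional set in Corollary \ref{cor} is finite. By Theorem \ref{crit} and the bound $L(\ad\pi,1)\gg1/\log k$ of \cite{HL}, it would suffice to have $\cE_B(\ad\pi)=o((\log k)^{-2})$. We reach $(\log k)^{-1+\eps}$. Theorem \ref{crit} also shows that any subconvex bound for $L(\ad\pi\times\sigma,1/2)$, polynomial in $C(\sigma)$, gives the conjecture with a power saving.

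\subsection{Main ideas of the proof}
Let $K$ be the splitting field of $Q$. Following the setup of \cite{Ne}, we restrict to $\PGL_2(\A)$ a vector in the base change of $\pi$ to $K$. We choose the vector so that $S(\varphi,Q,f)/k$ is essentially its inner product with a Poincar\'e series whose Sobolev norms do not grow with $k$. We then expand spectrally. Only upper bounds for the local integrals in Ichino's formula are needed, and these can be made uniform in all the data.

Polynomials such as $n^2+1$ require imaginary $K$. There we use an extreme vector in the minimal $\mathrm{SU}(2)$-type, whose matrix coefficient is a Gaussian integral.

The central values are bounded by Soundararajan's method \cite{So} for (i), and by log-free zero density estimates for (ii). Thorner \cite{Th} used such estimates in the same way to get a polylogarithmic exceptional set in quantum unique ergodicity for Maass forms.

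\subsection{Twisted equidistribution}
Fix a real quadratic field $K$. Let $\phi$ be a cuspidal Hecke eigenform on $\PGL_2(\A_K)$ of full level and weight $(k,-k)$, generating the weight $k$ discrete series at both real places. Its diagonal restriction $\res\phi$ is a function on $\mathbf Y=\SL_2(\Z)\backslash\mathbb H$. We give $\mathbf Y$ the hyperbolic measure and write $\Delta\geq0$ for its Laplacian.

\begin{theoremB}
There is an absolute $N$ such that, for every non-dihedral $\phi$ as above and every smooth $\Psi$ in the domain of $\Delta^N$,
\[
\frac1{\|\phi\|}\left|\int_{\mathbf Y}\res(\phi)\Psi-\frac3\pi\int_{\mathbf Y}\res(\phi)\int_{\mathbf Y}\Psi\right|
\ll_{K,\eps}\|(1+\Delta)^N\Psi\|_2\,(\log k)^{-1/8+\eps}.
\]
\end{theoremB}

The second main theorem of \cite{Ne} is the case where $\phi$ is the base change of a form on $\SL_2(\Z)$ and $\Psi$ is a fixed Hecke--Maass cusp form. The exponent is the same. Such lifts account for $O(k)$ of the $\asymp k^2$ eigenforms. The main term vanishes for them, but it is nonzero whenever the Asai $L$-function of $\phi$ has a pole at $1$. For the split algebra $\Q\times\Q$, the analogue of Theorem B is the decorrelation of eigenforms studied in \cite{Hu1}.

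\subsection{Plan for this paper}
Sections \ref{s:not}--\ref{s:weak} contain the local and analytic ingredients. Theorem \ref{crit}, Theorem A and Corollary \ref{cor} are proved in \S\ref{s:A}, and Theorem B in \S\ref{s:B}.

\section{Notation and preliminaries}\label{s:not}

All $L$-functions omit their archimedean factors. Put $G=\PGL_2$ and $[G]=G(\Q)\backslash G(\A)$. Let $n(x)=\left(\begin{smallmatrix}1&x\\&1\end{smallmatrix}\right)$, $a(y)=\left(\begin{smallmatrix}y&\\&1\end{smallmatrix}\right)$ and $U=\{n(x)\}$. Let $\psi$ be the character of $\A/\Q$ with $\psi_\infty(x)=e(x)=e^{2\pi ix}$.

Let $K$ be a quadratic field with discriminant $D$ and different $\mathfrak d$. Let $\Pi$ be a cuspidal representation of $G(\A_K)$ in one of two settings:
\begin{enumerate}
\item[(a)] $K$ is arbitrary and $\Pi$ is the base change of $\pi$. It is cuspidal, since a newform of squarefree level and trivial character is not dihedral.
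\item[(b)] $K$ is fixed and real, $d=1$, and $\Pi$ is generated by a form as in Theorem B.
\end{enumerate}
In both settings $\Pi$ is tempered, by Deligne and Blasius \cite{Bs}. Its Asai transfer $\tau$ is a tempered self-dual isobaric representation of $\GL_4(\A)$ \cite{Kr,Ra2}. In setting (a) we have $\tau=\ad\pi\boxplus\chi_D$ and $C(\ad\pi)\ll k^2$. In setting (b) we have $C(\tau)\ll k^2$.

We use a parameter $M\geq|D|$, and write $X\lesssim Y$ for $|X|\ll M^{O(1)}Y$.

Let $W_{\mathrm f}=\prod_pW_p$ be the finite Whittaker newvector of $\Pi$ with respect to $\psi\circ\tr$, normalized by
\[
W_{\mathrm f}(a(\alpha))=\lambda_\Pi(\alpha\mathfrak d)\,\Nm(\alpha\mathfrak d)^{-1/2}.
\]
If $D>0$, we take the vector of weight $(k,-k)$ at infinity:
\[
W_\infty(a(y))=W_k(y_1)W_k(-y_2),\qquad W_k(y)=1_{y>0}\,\Gamma(k)^{-1/2}(4\pi y)^{k/2}e^{-2\pi y}.
\]
It is invariant under the diagonal $\SO(2)$.

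If $D<0$, put $\nu=2k-2$. Then $\Pi_\infty$ is realized by right translation on the functions on $\C^2\setminus\{0\}$ with $v(zx)=|z|^{-2}(z/|z|)^\nu v(x)$. We take
\[
v(x_1,x_2)=\frac{x_2^\nu}{(|x_1|^2+|x_2|^2)^k},
\]
and let $W_\infty$ be $\sqrt k$ times its Jacquet integral. Thus for $h\in\SL_2(\C)$,
\begin{equation}\label{jacquet}
W_\infty(a(\alpha)h)=\sqrt k\,|\alpha|\Bigl(\frac\alpha{|\alpha|}\Bigr)^{k-1}\int_\C v((1,z)h)\,e(-\tr(\alpha z))\,dz,
\end{equation}
the integral being a Fourier transform.

In both cases $\int|W_\infty(a(y))|^2d^\times y\asymp1$. For $D<0$ this follows from Plancherel and $\int_\C|v(1,z)|^2dz=\pi/(\nu+1)$. Put $W=W_{\mathrm f}W_\infty$ and $\phi(g)=\sum_{\alpha\in K^\times}W(a(\alpha)g)$. Rankin--Selberg theory \cite[Lem.~2.2.3]{MV} gives
\begin{equation}\label{norm}
\|\phi\|^2\lesssim L(\ad\Pi,1),\qquad\text{and}\quad\|\phi\|^2\asymp L(\ad\Pi,1)\ \text{ in setting (b)}.
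\end{equation}

We say that $g\in G(\A_{K,\mathrm f})$ has \emph{height at most $M$} if it has a representative with $mg$ and $mg^{-1}$ integral for some positive integer $m\leq M$. In that case $gW_{\mathrm f}$ is fixed by the principal congruence subgroup of level $q=dm^2$. So is the rapidly decreasing function
\[
F_g(h)=\phi(hg)\qquad(h\in[G]).
\]

\section{Base change}

We work in setting (a), with $Q(x)=a(x-\omega)(x-\bar\omega)$ and $K=\Q(\omega)$. Put $\delta_Q=b^2-4ac$ and
\[
\alpha(x)=\frac{x-\bar\omega}{\omega-\bar\omega}.
\]
This is a bijection from $\Q$ onto the elements of $K$ of trace one, and
\begin{equation}\label{alpha}
\Nm\alpha(x)=-aQ(x)/\delta_Q,\qquad\tr(\omega\alpha(x))=x.
\end{equation}

\begin{lemma}\label{finite}
There are finitely many $g_j\in G(\A_{K,\mathrm f})$ of height $\ll\|Q\|^{O(1)}$, and scalars $\gamma_j$ with $\sum|\gamma_j|\ll\|Q\|^{O(1)}$, such that for all $x\in\Q$,
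\[
\sum_j\gamma_jW_{\mathrm f}(a(\alpha(x))g_j)=1_\Z(x)\,\lambda(|Q(x)|)\,|\Nm\alpha(x)|^{-1/2}.
\]
\end{lemma}

\begin{proof}
The right side is the product over $p$ of
\[
\Lambda_p(x)=1_{\Z_p}(x)\,\lambda(p^{v_p(Q(x))})\,|\Nm\alpha(x)|_p^{1/2}.
\]
Since $2a,2b,c\in\Z$, the number $m=16d|a\delta_Q|$ is an even integer.

Suppose $p\nmid m$. Then $\omega$ is integral at $p$ and $\omega-\bar\omega$ is a unit, so $\alpha(x)$ is integral exactly when $x\in\Z_p$. Having trace one, it is then divisible by at most one prime above $p$, and that prime is split. Hence $\Lambda_p(x)=W_p(a(\alpha(x)))$.

Suppose $p\mid m$. Let $r$ be a large absolute multiple of $v_p(m)$, and let $X=x_0+p^r\Z_p$ with $x_0\in\Z$. Then $\alpha$ is constant modulo $p$ on $X$. We claim that
\begin{equation}\label{onX}
\Lambda_p(x)=\gamma\,W_p(a(\beta\alpha(x)))\qquad(x\in X\cap\Q),
\end{equation}
where $|\gamma|\leq p^{O(r)}$ and $\beta\in K_p^\times$ has valuations $O(r)$. There are two cases.
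\begin{itemize}
\item No component of $\alpha$ vanishes on $X$. Then the valuations of $\alpha(x)$ are constant on $X$ and are $O(r)$. (If $K_p$ is a field, use that $\tr\alpha=1$ forces $|\alpha|_p\geq1$.) So $\Lambda_p$ is constant on $X$, and we choose $\beta$ with $\beta\alpha(x_0)\mathfrak d$ trivial at $p$.
\item The prime $p$ splits and one component of $\alpha=(\alpha_1,1-\alpha_1)$, say the first, vanishes somewhere on $X$. Then the second is a unit on $X$. By \eqref{alpha} we may take $\beta=(\delta_Q/a,1)$ and $\gamma=|\delta_Q/a|_p^{-1/2}$.
\end{itemize}

As a function on all of $\Q$, the right side of \eqref{onX} is supported in $p^{-O(r)}\Z_p$. On that set $1_X(x)$ is a finite average of characters $\psi_p(s(x-x_0))$ with $s\in p^{-r}\Z_p$. By \eqref{alpha},
\[
\psi_p(sx)\,W_p(a(\beta\alpha(x)))=W_p\bigl(a(\alpha(x))\,n(s\omega)a(\beta)\bigr).
\]
Now sum over the $p^r$ classes $X$ and multiply over $p\mid m$.
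\end{proof}

\section{Twisted triple products}

For $h\in G(\Q_v)$, let $\|h\|$ be the norm of a representative divided by $|\det h|_v^{1/2}$. We use the Hilbert--Schmidt norm at infinity and the maximum norm elsewhere. The set $\{\|h\|\leq R\}$ has volume $O(R^2)$.

\begin{lemma}\label{mc}
We have
\[
\int_{G(\R)}|\langle hW_\infty,W_\infty\rangle|\,\|h\|^{-1/3}\,dh\ll1/k.
\]
\end{lemma}

\begin{proof}
Suppose $D>0$. The matrix coefficient vanishes off the identity component. On that component it has modulus $(4/(2+\|h\|^2))^k$, and the bound follows.

Suppose $D<0$. Since $a(-1)$ acts on $v$ by a scalar, we may integrate over $h=(h_{ij})\in\SL_2(\R)$. Put $\Phi(x)=x_2^\nu e^{-|x|^2}$. Then $v(x)$ is proportional to $\int_0^\infty\Phi(tx)t^2d^\times t$, so $\langle hv,v\rangle$ is proportional to
\[
\int_0^\infty t^2\int_{\C^2}\Phi(txh)\overline{\Phi(x)}\,dx\,d^\times t.
\]
With $H=1+t^2hh^{\mathsf T}$, the inner Gaussian integral equals $\pi^2\nu!\,t^\nu(H^{-1}h)_{22}^\nu/\det H$. Put $\rho=t^2+t^{-2}+\|h\|^2$. Then $\det H=t^2\rho$ and $(H^{-1}h)_{22}=(h_{22}+t^2h_{11})/\det H$. So $\langle hv,v\rangle$ is proportional to
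\begin{equation}\label{gauss}
\int_0^\infty\Bigl(\frac{2(th_{11}+h_{22}/t)}\rho\Bigr)^\nu\frac{d^\times t}\rho.
\end{equation}
At $h=1$ this is $\asymp k^{-1/2}$. It therefore suffices to bound the integral of \eqref{gauss} against $\|h\|^{-1/3}dh$ by $O(k^{-3/2})$.

Put $s=t+1/t$, and let $rs$ be the distance from $h$ to the nearer of $\pm\operatorname{diag}(t,1/t)$. The quantity in parentheses in \eqref{gauss} has modulus $1-r^2s^2/\rho$, and $\rho\asymp s^2(1+r^2)$. The region $r>1/4$ thus contributes
\[
\ll e^{-c'k}\int\|h\|^{-7/3}\log(2\|h\|)\,dh\ll e^{-c'k}
\]
for some $c'>0$.

For $r\leq r_0\leq1/4$ we have $\|h\|\asymp s$, and these $h$ form a set of volume $O(r_0^3s^2)$. For $t\geq1$ this is seen from $dh=dh_{11}dh_{12}dh_{21}/|h_{11}|$, and the case $t\leq1$ is symmetric. The region $r\leq1/4$ therefore contributes $\ll k^{-3/2}\int s^{-1/3}d^\times t\ll k^{-3/2}$.
\end{proof}

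\begin{proposition}\label{period}
Let $g$ have height at most $M$, and let $q$ be as in \S\ref{s:not}. Let $u\in\sigma$ be a unit pure tensor of level $q$ that is an $\SO(2)$-eigenvector. Let $\Psi$ be the corresponding cusp form or Eisenstein series. Then
\[
\Bigl|\int_{[G]}F_g\Psi\Bigr|^2\lesssim\frac{C(\sigma)\,|L(\tau\times\sigma,1/2)|}k.
\]
\end{proposition}

\begin{proof}
Let $S$ consist of $\infty$ and the primes dividing $2qD$. Write $W'=gW$ and
\[
I_v=\int_{G(\Q_v)}\langle hW'_v,W'_v\rangle\langle hu_v,u_v\rangle\,dh.
\]
By \cite{CHH}, the matrix coefficient of a unit vector in a tempered representation is at most the Harish-Chandra function times the dimension of the span of the vector under the maximal compact subgroup. This applies to $\Pi_v$, whose Harish-Chandra function is $\ll\|h\|^{-2+\eps}$ on $G(\Q_v)$. It also applies to $\sigma_v\otimes\sigma_v$, because the exponents of $\sigma_v$ are at most $7/64$ \cite{BB}. So $\langle hu_v,u_v\rangle\ll\|h\|^{-1/3}$, up to a power of the local level. Together with Lemma \ref{mc}, this gives
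\begin{equation}\label{local}
\prod_{v\in S}I_v\lesssim1/k.
\end{equation}

For cuspidal $\sigma$, Ichino's formula \cite{Ic} for the algebra $K\times\Q$ reads
\[
\Bigl|\int F_g\Psi\Bigr|^2=c_S\,\|\phi\|^2\frac{L^S(\tau\times\sigma,1/2)}{L^S(\ad\Pi,1)L^S(\ad\sigma,1)}\prod_{v\in S}I_v.
\]
Here $c_S\lesssim1$ accounts for measures and local norms. Restoring the Euler factors at $S$ costs $M^{O(1)}$. The claim follows from \eqref{norm}, \eqref{local} and the bound $L(\ad\sigma,1)\gg1/C(\sigma)$ of \cite{HL}.

For $\sigma=\chi\boxplus\chi^{-1}$, put $\theta=1/\sqrt D$. Unfolding and analytic continuation \cite{Fl} give
\[
\int F_g\Psi=\frac{L^S(\tau\times\chi,1/2)}{L^S(\chi^2,1)}\prod_{v\in S}Z_v,\qquad
Z_v=\int_{U\backslash G(\Q_v)}W'_v(a(\theta)h)u_v(h)\,dh,
\]
up to normalization of measures. The $Z_v$ converge absolutely because $\Pi_v$ is tempered.

We claim that $I_v=c_v|Z_v|^2$, where $c_v$ depends only on the measures and on $|D|_v$; compare \cite[Lem.~3.4.2]{MV}. Writing the inner product on $\sigma_v$ as an integral over the maximal compact subgroup gives
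\[
I_v=\int\overline{u_v(\kappa)}\int_{G(\Q_v)}\langle hW'_v,\kappa W'_v\rangle u_v(h)\,dh\,d\kappa.
\]
Fourier inversion in the Kirillov model gives
\[
\int\langle n(x)hW'_v,\kappa W'_v\rangle\,dx=c_v\int_{\Q_v^\times}W'_v(a(y\theta)h)\overline{W'_v(a(y\theta)\kappa)}\,\frac{d^\times y}{|y|}.
\]
Integrating the first factor against $u_v(h)$ over $U\backslash G(\Q_v)$ produces $|y|^{1/2}\bar\chi_v(y)Z_v$. The remaining integral over $y$ and $\kappa$ is then $\overline{Z_v}$, which proves the claim.

We conclude from \eqref{local}, the classical bound $L(\chi^2,1)^{-1}\ll C(\chi)$, and the identity $|L(\tau\times\chi,1/2)|^2=L(\tau\times\sigma,1/2)$.
\end{proof}

\begin{corollary}\label{spectral}
Let $P\in C_c^\infty([G])$ have level $q$ and be orthogonal to the one-dimensional automorphic representations. Then
\[
\int_{[G]}F_gP\lesssim\cE_B(\tau)^{1/2}\,\|P\|_N,
\]
where $\|\cdot\|_N$ is the $L^2$-Sobolev norm of order $N$. Both $N$ and the exponent of $M$ depend only on $B$.
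\end{corollary}

\begin{proof}
Apply Parseval's formula, using orthonormal bases of vectors as in Proposition \ref{period}. The basis vectors whose spectral parameter and weight are at most $R\geq2$ have total spectral measure $(qR)^{O(1)}$, and satisfy $C(\sigma)\ll(qR)^{O(1)}$. The claim follows by Cauchy--Schwarz.
\end{proof}

\section{Asymptotics of archimedean integrals}

Let $\iota\in K\otimes\R$ be $(1,-1)$ if $D>0$, and $i$ if $D<0$. Let $\eta$ be a smooth function on $G(\R)$ with $\eta(n(x)h)=e(-x)\eta(h)$, compactly supported modulo $U(\R)$. For invertible $\alpha=1/2+t\iota$, put
\[
V(t)=k\,|\Nm\alpha|^{-1/2}\int_{U\backslash G(\R)}W_\infty(a(\alpha)h)\,\eta(h)\,dh.
\]

\begin{proposition}\label{arch}
There is an absolute $\eps_0>0$ with the following property. Let $M\leq k^{\eps_0}$, and let $w$ be supported in $[1/M,M]$ with $w^{(j)}\ll_jM^j$. Then one can choose $\eta$, supported in $U(\R)\{\|h\|\lesssim1\}$ and with each fixed derivative $\lesssim1$, so that
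\[
V(t)=w(t/k)+O\bigl(k^{-1/3}(1+|t|/k)^{-2}\bigr).
\]
\end{proposition}

\begin{proof}
We take $\eta$ supported on the identity component, and absorb into it the normalization of Haar measure. Put $Z=k^{1/100}$. We choose $\eps_0$ so that $M$ is at most a very small power of $Z$.

\emph{The case $D>0$.} Take $\eta$ right $\SO(2)$-invariant, with $\eta(a(y))/y=s\,w(s)$ at $y=1/(4\pi s)$. Then $V(t)=0$ for $t<1/2$. For $t>1/2$,
\[
V(t)=\Bigl(1-\frac1{4t^2}\Bigr)^{(k-1)/2}\int_0^\infty\frac ku\,w\Bigl(\frac tu\Bigr)\frac{u^ke^{-u}}{\Gamma(k)}\,d^\times u.
\]
The gamma distribution has negligible mass outside $|u-k|\leq Z\sqrt k$, and it decays exponentially beyond $2k$. Hence $V(t)\ll k^{-10}(1+t)^{-2}$ unless $1/(2M)\leq t/k\leq2M$. In that range the first factor is $1+O(M^2/k)$, and the integral is $w(t/k)+O(M^2Zk^{-1/2})$.

\emph{The case $D<0$.} Fix $\chi_0\in C_c^\infty(1,2)$ with $\int\chi_0(s)s^{-2}ds=1$. For a function $\tilde w$ to be chosen, put
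\[
\eta\begin{pmatrix}0&-1/s\\s&u/s\end{pmatrix}=\frac{\chi_0(s)\tilde w(u)}s\qquad(s>0).
\]
The measure on $U\backslash G(\R)$ is $ds\,du/s$ in these coordinates. With $z=x+iy$, formula \eqref{jacquet} gives
\[
V(t)=k^{3/2}\Bigl(\frac\alpha{|\alpha|}\Bigr)^{k-1}\iiint\chi_0(s)\tilde w(u)\,\frac{(1-uz)^\nu\,e(2ty-x)}{(s^4|z|^2+|1-uz|^2)^k}\,dz\,du\,ds.
\]
Define $\tilde w$ by
\begin{equation}\label{wtilde}
\frac{2\pi^{3/2}k}\nu\Bigl(\frac\alpha{|\alpha|}\Bigr)^{k-1}\tilde w\Bigl(\frac{4\pi t}\nu\Bigr)=w\Bigl(\frac tk\Bigr).
\end{equation}
Since $\arg\alpha=\pi/2-\arctan(1/2t)$ for $t>0$, we have $\tilde w^{(j)}\ll_jM^{O(j)}$.

We localize the integral in three steps.
\begin{itemize}
\item For $|z|\geq Zk^{-1/2}$, the $j$th derivatives in $z$ of $(1-uz)^\nu(s^4|z|^2+|1-uz|^2)^{-k}$ are $\ll_jk^{O(j+1)}e^{-Z}(1+|z|)^{-2-j}$. Integrating by parts twice, we may smoothly restrict to $|z|\leq2Zk^{-1/2}$ with error $O(k^{-10}|\alpha|^{-2})$.
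\item In this region each $y$-derivative of the same quotient costs at most $kM^{O(1)}$. So $V(t)\ll k^{-10}t^{-2}$ for $|t|\geq Zk$.
\item The quotient has phase $\nu\arg(1-uz)$, whose $u$-derivative is $-\nu y/|1-uz|^2$ and whose higher $u$-derivatives are $O(k|y|)$. Its modulus has bounded $u$-derivatives, since $k|z|^3\ll1$. Integrating by parts in $u$, we may restrict to $|y|\leq Z/k$.
\end{itemize}

In what remains, the quotient times $e(-x)$ equals $e^{-i\nu uy-ks^4x^2}+O(Z^4k^{-1/2})$. The region of integration has volume $O(MZ^2k^{-3/2})$, so this error contributes $O(Z^7k^{-1/2})$ to $V(t)$.

In the main term we may extend the integrals over $x$ and $y$ to $\R$ at negligible cost. The $x$-integral is $s^{-2}\sqrt{\pi/k}$. By Fourier inversion, the integral over $u$ and $y$ is $(2\pi/\nu)\tilde w(4\pi t/\nu)$. So the main term is $w(t/k)$, by \eqref{wtilde}. As $Z^9k^{-1/2}\leq k^{-1/3}$, the error is acceptable for $|t|\leq Zk$.
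\end{proof}

\section{Weak subconvexity, uniformly in the twist}\label{s:weak}

To sum over the spectrum we need Soundararajan's bound \cite{So} with polynomial dependence on the twist. We give a proof, which follows his strategy of damping the large values of the $L$-function near the line $\Re s=1$. For uniform bounds of this kind without the Ramanujan hypothesis, see \cite{ST,Hu2}.

\begin{proposition}\label{weak}
There is an absolute $B_0$ with the following property. Let $\tau$ be a tempered isobaric representation over $\Q$ of degree at most $4$ and arithmetic conductor $q_\tau$. Let $\sigma$ be a unitary cuspidal representation of $\GL_r(\A)$ with $r\leq2$. Then for $X\geq\max(10,C(\tau))$,
\[
L(\tau\times\sigma,1/2)\ll(q_\tau C(\sigma))^{B_0}X^{r/4}(\log X)^{-1+\eps}.
\]
\end{proposition}

\begin{proof}
Put $L(s)=L(\tau\times\sigma,s)$, $C=2q_\tau C(\sigma)$ and $\cL=\log X$. We may assume that $X$ is large in terms of $\eps$. Write $-L'/L=\sum b(n)\Lambda(n)n^{-s}$. Then $|b(n)|\leq8n^{7/64}$, and $|b(p)|\leq4|\lambda_\sigma(p)|$ at unramified primes.

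By \cite[Lem.~2.3, Thm.~2.4]{ST}, we have
\[
\sum_p\frac{|\lambda_\sigma(p)|^2\log p}{p^{1+\delta}}\ll\frac1\delta+\log C,\qquad
\sum_{x<p\leq ex}|\lambda_\sigma(p)|^2\log p\ll x
\]
for $0<\delta\leq1$ and $x\geq x_0=C^{O(1)}$. Consequently
\begin{equation}\label{primes}
\sum_{p\leq x_0}\frac{|b(p)|}p\ll\log C,\qquad\sum_{x<p\leq ex}\frac{|b(p)|^2\log p}p\ll1\quad(x\geq x_0),
\end{equation}
and for every $x\geq1$,
\begin{equation}\label{dyadic}
\sum_{x<n\leq ex}\frac{|b(n)|\Lambda(n)}n\ll C^{O(1)}.
\end{equation}

\emph{Step 1: damping.} Fix a large integer $J$, and put $H=J^{-1}\log\cL$ and $s=1+1/\cL+it$. For $0\leq j<J$, let $P_j(t)$ be the sum of $b(p)p^{-s}$ over $p>x_0$ with $e^{jH}<\log p\leq e^{(j+1)H}$. By \eqref{primes},
\[
\log|L(s)|\leq\sum_j|P_j(t)|+O(\log C),\qquad|P_j(t)|\leq A_0H,
\]
where $A_0$ is an absolute integer.

For $j\geq1$, choose a maximal $e^{-jH}$-separated set $\mathcal T_j\subset[-\cL,\cL]$ on which $|P_j|\geq H/J$, and let $R$ be its size. For distinct $t,t'\in\mathcal T_j$, the prime number theorem shows that the sum of $p^{-1-i(t-t')}$ over $e^{jH}<\log p\leq e^{(j+1)H}$ is $O_J(1)$. Cauchy--Schwarz and \eqref{primes} then give
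\[
(RH/J)^2\ll H\bigl(RH+O_J(R^2)\bigr),
\]
so that $R\ll J^2$.

Let $\mathcal T$ be the multiset formed by the $\mathcal T_j$ and the ordinates of the poles of $L$, of which there are at most eight. Put
\[
\Omega(s)=e^{(s-1/2)^2}\prod_{\gamma\in\mathcal T}\Bigl(\frac{(s-1-i\gamma)(s-i\gamma)}{1/4+\gamma^2}\Bigr)^{A_0+1}.
\]
Then $|\Omega(1/2)|=1$ and $\Omega(1-\bar s)=\overline{\Omega(s)}$. Each quotient in the product is $O(1+|s|^2)$, uniformly in $\gamma$.

If $j\geq1$, $|t|\leq\cL$ and $|P_j(t)|\geq H/J$, then $s-1-i\gamma\ll e^{-H}$ for some $\gamma\in\mathcal T_j$. The corresponding factor compensates for $e^{|P_j(t)|}$, both in $\Omega$ and in $\Omega'$. The other $P_j$ contribute at most $e^{(A_0+1)H}$, and for $|t|>\cL$ the Gaussian dominates. Taking $J$ large in terms of $\eps$, we get
\begin{equation}\label{damped}
|L(s)|\bigl(|\Omega(s)|+|\Omega'(s)|\bigr)\ll\mathcal M e^{-t^2/2},\qquad\mathcal M=C^{O(1)}\cL^\eps.
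\end{equation}
By the maximum principle, \eqref{damped} holds throughout $1+1/\cL\leq\Re s\leq2$.

\emph{Step 2: Hal\'asz's argument.} Put
\[
\Theta(u)=\frac1{2\pi i}\int_{(2)}L(s)\Omega(s)e^{u(s-1)}ds,
\]
and define $\Theta_1$ in the same way with $\Omega'$. By \eqref{damped}, each of $\Theta,\Theta',\Theta_1$ is $O(\mathcal M\min(e^u,e^{u/\cL}))$. Differentiating $L\Omega$ gives
\[
u\Theta(u)=\sum_n\frac{b(n)\Lambda(n)}n\Theta(u-\log n)-\Theta_1(u).
\]
So for $1\leq u\leq2\cL$, by \eqref{dyadic},
\begin{equation}\label{halasz}
u\Theta(u)\ll\mathcal M+C^{O(1)}\int_{-\infty}^u(|\Theta|+|\Theta'|).
\end{equation}

For $1\leq Y\leq\cL$, apply Plancherel on $\Re s=1+1/Y$. By \eqref{damped},
\[
\int_\R u^2(|\Theta|^2+|\Theta'|^2)e^{-2u/Y}du\ll\mathcal M^2\int_\R\Bigl(1+\Bigl|\frac{L'}L(s)\Bigr|^2\Bigr)e^{-t^2/2}dt\ll C^{O(1)}\mathcal M^2Y.
\]
The last step follows by expanding the square and using \eqref{dyadic}. Cauchy--Schwarz now bounds $\int_Y^{2Y}(|\Theta|+|\Theta'|)$ by $C^{O(1)}\mathcal M$. Summing dyadically in \eqref{halasz}, we obtain
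\begin{equation}\label{theta}
\Theta(u)\ll C^{O(1)}\cL^{2\eps}/u\qquad(1\leq u\leq2\cL).
\end{equation}

\emph{Step 3: the functional equation.} Let $\mathcal G(s)L(s)$ be the completed $L$-function, conductor included. Its poles are cancelled by $\Omega$. The functional equation and the symmetry of $\Omega$ give
\[
|L(1/2)|\leq2\Bigl|\int_\R\Theta(u)e^{u/2}V_0(u)\,du\Bigr|,
\]
where
\[
V_0(u)=\frac1{2\pi i}\int_{(1)}\frac{\mathcal G(1/2+z)}{\mathcal G(1/2)}e^{z^2-uz}\frac{dz}z.
\]
Use Stirling's formula on $\Re z=1/4$ and $\Re z=1$, together with $C(\tau\times\sigma)\ll X^rC^4$. This gives
\[
e^{u/2}V_0(u)\ll C^{O(1)}X^{r/4}e^{-|u-r\cL/2|/4}.
\]
The proposition follows from \eqref{theta} and the crude bound for $\Theta$ outside $[1,2\cL]$.
\end{proof}

\section{Proof of Theorem A}\label{s:A}

\begin{proof}[Proof of Theorem \ref{crit}]
By a dyadic partition of unity, we may assume that $f$ is supported in $[Y/2,2Y]$ with $(y\partial_y)^jf\ll_j1$, provided we lose only a fixed power of $Y+1/Y$. Let $M$ be a large fixed power of $2d\|Q\|(Y+1/Y)$. If $M>k^{\eps_0}$, the claim follows from Deligne's bound. So assume $M\leq k^{\eps_0}$.

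Label the roots of $Q$ so that $\alpha(x)=1/2+t(x)\iota$, where
\[
t(x)=|a|\,|\delta_Q|^{-1/2}(x+b/2a).
\]
Define $w$ by $w(t(x)/k)=f(x/k)$, and take $\eta$ from Proposition \ref{arch}.

Let $g_j,\gamma_j$ be as in Lemma \ref{finite}, with corresponding levels $q_j$. Extend $\eta$ to $G(\A)$ as follows: the finite component equals $\psi_{\mathrm f}(-x)$ at $n(x)\kappa$ for $\kappa$ in the principal congruence subgroup of level $q_j$, and vanishes elsewhere. Put
\[
P_j(h)=\sum_{\gamma\in U(\Q)\backslash G(\Q)}\eta(\gamma h).
\]
A unimodular plane lattice has $O(1+R^2)$ primitive vectors of length at most $R$. So this sum has $\lesssim1$ nonzero terms, and $\|P_j\|_N\lesssim1$ for fixed $N$. By unfolding, $P_j$ is orthogonal to the one-dimensional representations, and
\[
\int_{[G]}F_{g_j}P_j=\frac{v_j}k\sum_{x\in\Q}W_{\mathrm f}(a(\alpha(x))g_j)\,|\Nm\alpha(x)|^{1/2}\,V(t(x)),
\]
with a volume factor $v_j\gg q_j^{-3}$.

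Multiply by $\gamma_j/v_j$ and sum over $j$. Lemma \ref{finite} and Corollary \ref{spectral} give
\[
\frac1k\sum_{n\in\Z}\lambda(|Q(n)|)V(t(n))\lesssim\cE_{B+1}(\tau)^{1/2}\lesssim\cE_B(\ad\pi)^{1/2},
\]
where the last step is the convexity bound for $L(\sigma\otimes\chi_D,1/2)$. By Proposition \ref{arch} and Deligne's bound, replacing $V(t(n))$ by $f(n/k)$ changes the left side by $\lesssim k^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Proposition \ref{weak}, applied to $\ad\pi$ with $X\asymp k^2$, gives
\begin{equation}\label{E}
\cE_{B_0}(\ad\pi)\ll(\log k)^{-1+\eps}.
\end{equation}
With Theorem \ref{crit} this proves (i).

For (ii) we quote two results. Let $\sigma_0$ be a cuspidal representation of $\PGL_2(\A)$ or a Dirichlet character. Let $0\leq\delta<1/2$ and $X\geq2$.
\begin{itemize}
\item (Brumley--Thorner--Zaman \cite{BTZ}.) As $\rho$ ranges over the cuspidal representations of $\PGL_3(\A)$ with $C(\rho)\leq X$, the functions $L(\rho\times\sigma_0,s)$ have in total $\ll(C(\sigma_0)X)^{O(\delta)}$ zeros in $\Re s>1-\delta$, $|\Im s|\leq X$.
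\item (Soundararajan--Thorner \cite[Thm.~1.1]{ST}.) Let $L(s)$ be one of these functions or a vertical shift of one, with analytic conductor $\mathcal C$. If it has no zero in $\Re s>1-\delta$, $|\Im s|\leq6$, then $L(1/2)\ll|L(3/2)|^2\,\mathcal C^{1/4-10^{-9}\delta}$.
\end{itemize}

Put $\delta=4\cdot10^9\log R/\log T$. If $\delta\geq1/4$, there are only $O(R^{O(1)})$ forms in all, so assume $\delta<1/4$. Call $\pi$ exceptional if $L(\ad\pi\times\sigma_0,s)$ vanishes in $\Re s>1-\delta$, $|\Im s|\leq T+6$, for some $\sigma_0$ with $C(\sigma_0)\leq T^\delta$.

There are $\ll T^{O(\delta)}$ such $\sigma_0$. The lift $\ad\pi$ determines $\pi$ up to a twist \cite{Ra1}, hence determines it uniquely at squarefree level with trivial character. By the first result, the number of exceptional forms is $\ll T^{O(\delta)}=R^{O(1)}$.

Let $\pi$ be non-exceptional. For $C(\sigma)\leq T^\delta$, the second result gives
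\[
L(\ad\pi\times\sigma,1/2)\ll k^{1-10^{-9}\delta}C(\sigma).
\]
For $C(\sigma)>T^\delta$, estimate \eqref{E} bounds the same value by $k^{1-\delta}C(\sigma)^{B_0+1}$. As $k>\sqrt T$, we conclude that
\[
\cE_{B_0+1}(\ad\pi)\ll k^{-10^{-9}\delta}\leq R^{-2}.
\]
Also $k^{-1/4}\leq1/R$. So (ii) follows from Theorem \ref{crit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (i), apply Theorem A(ii) with $T=2^{2^j}$ and $R=(\log T)^2$ for each $j\geq1$, and use $L(\ad\pi,1)\gg1/\log k$. Part (ii) is immediate from Theorem A(i).

For (iii), we use two estimates from \cite[\S9]{Ne}:
\begin{align*}
k^{-1}S(\varphi,Q,f)&\ll\|Q\|^{O(1)}(\log k)^\eps\exp\sum_{\substack{p\leq k\\p\text{ split in }K}}\frac{2|\lambda(p)|-2}p,\\
L(\ad\pi,1)&\gg(\log k)^{-1-\eps}E,\qquad E=\exp\sum_{p\leq k}\frac{\lambda(p)^2}p.
\end{align*}
The sum of $1/p$ over split $p\leq k$ is $\frac12\log\log k+O(\log(2\|Q\|))$. Since $2|\lambda|\leq2\lambda^2+1/2$, the first bound is $\ll\|Q\|^{O(1)}(\log k)^{-3/4+\eps}E^2$. Its geometric mean with the bound of Theorem A(i) is $\|Q\|^{O(1)}(\log k)^{-5/8+\eps}E$. Dividing by $L(\ad\pi,1)$ gives (iii).
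\end{proof}

\section{Proof of Theorem B}\label{s:B}

We work in setting (b), with $\phi$ normalized as in \S\ref{s:not} and $F=\res\phi$. We may assume that $k$ is large. Put
\[
E=\exp\sum_{\Nm\fp\leq k}\frac{\lambda_\Pi(\fp)^2}{\Nm\fp}.
\]

\begin{lemma}\label{lower}
We have $\|\phi\|^2\gg E/\log k$.
\end{lemma}

\begin{proof}
The argument is that of \cite[Lem.~2]{HS}. The lift $\ad\Pi$ is cuspidal. By the standard zero-free region and the absence of Siegel zeros on $\GL_3$ \cite{HR,Ba}, each nontrivial zero $\rho$ of $L(s)=L(\ad\Pi,s)$ has $|1-\rho|\gg1/\log k$.

For $1\leq s\leq s_0=1+1/\log k$, the Hadamard product gives
\[
\frac{L'}L(s)=\sum_\rho\Re\frac1{s-\rho}+O(\log k).
\]
The sum is $O(\log k)$ at $s_0$, by temperedness. Each term is nonnegative and at most a constant times its value at $s_0$. Hence $L(1)\asymp L(s_0)\asymp E/\log k$, and \eqref{norm} applies.
\end{proof}

The function $\lambda_\Pi$ need not be Galois invariant, so the sieve bound of \cite{Ne} does not apply to it. We run Holowinsky's argument \cite{Ho} with ideals instead.

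\begin{lemma}\label{sieve}
Let $\ell\neq0$ and $x\geq3$. Let $\xi$ run over the algebraic integers $(n+\ell\sqrt D)/2$ with $1\leq n\leq x$. Then
\[
\sum_\xi|\lambda_\Pi(\xi)|\ll|\ell|\,x\,(\log x)^{-1+\eps}\exp\sum_{\Nm\fp\leq x}\frac{|\lambda_\Pi(\fp)|}{\Nm\fp}.
\]
\end{lemma}

\begin{proof}
By the divisor bound, we may assume that $x$ is large and $|\ell|\leq x$. The $\xi$ are translates of one another by consecutive rational integers.

Let $\fa$ be an ideal dividing some $\xi$, and let $a$ be the least positive integer in $\fa$. Then $\Nm\fa/a$ is a rational integer dividing $\fa$, so it divides $\ell$. Thus $\fa\mid\xi$ defines one progression of modulus $a\geq\Nm\fa/|\ell|$. If $\Nm\fa\leq x$, it has $O(|\ell|x/\Nm\fa)$ terms.

The number of ideal divisors of $\xi$ is bounded by a fixed power of the number of divisors of some $\fa\mid\xi$ with $\Nm\fa\leq x$, up to a constant \cite{La}. Therefore
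\begin{equation}\label{second}
\sum_\xi\lambda_\Pi(\xi)^2\ll|\ell|x(\log x)^{O(1)}.
\end{equation}

Put $u=\eps\log\log x$ and $z=x^{1/u}$. Write $(\xi)=\fa\mathfrak b$, where $\fa$ collects the prime factors lying above $p\leq z$. Then $\mathfrak b$ has at most $3u$ prime factors, so $|\lambda_\Pi(\mathfrak b)|\leq(\log x)^{3\eps}$.

Suppose $\Nm\fa>x^{1/2}$. Then $\fa$ has a divisor of norm in $[x^{1/3},x^{1/2}]$. Rankin's trick with exponent $\log u/(2\log z)$ bounds the number of such $\xi$ by
\[
|\ell|x(\log x)^{O(1)}\exp\bigl(-\tfrac16u\log u+O(\sqrt u)\bigr).
\]
This saves every power of $\log x$. By \eqref{second} and Cauchy--Schwarz, these $\xi$ contribute acceptably.

Now fix $\fa$ with $\Nm\fa\leq x^{1/2}$. Within the progression $\fa\mid\xi$, two residue classes are excluded modulo each split prime $p\leq z$ not dividing $2\ell\,\Nm\fa$. The upper bound sieve leaves
\[
\ll\frac{|\ell|x}{\Nm\fa}\,\frac{(\log\log x)^2}{\log z}
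\]
terms. Multiply by $|\lambda_\Pi(\fa)|(\log x)^{3\eps}$, sum over $\fa$, and rename $\eps$.
\end{proof}

\begin{proposition}\label{cusp}
Let $u$ be an $L^2$-normalized Hecke--Maass cusp form on $\mathbf Y$ with eigenvalue $\mu$. Then
\[
\int_{\mathbf Y}Fu\ll\mu^{O(1)}(\log k)^{-3/4+\eps}E.
\]
\end{proposition}

\begin{proof}
By the approximate functional equation for periods \cite[Prop.~6.1 and \S7]{Ne}, there is a fixed function $h(y)\ll_N\min(1,y^N)$ such that
\[
\int_{\mathbf Y}Fu=\int_0^\infty h(y)\int_0^1(Fu)(x+iy)\,dx\,\frac{dy}{y^2}.
\]
Write $u=\sum_{\ell\neq0}u_\ell(y)e(-\ell x)$. Standard bounds for the $K$-Bessel function give $u_\ell(y)\ll_N\mu^{O_N(1)}(1+|\ell|y)^{-N}$. Hence
\[
h(y)u_\ell(y)/y\ll_N\mu^{O_N(1)}|\ell|^{-N}(y+1/y)^{-N}.
\]

The $\ell$th Fourier coefficient of $F$ is a sum over $\alpha=\ell/2+t\iota$, where $t=n/(2\sqrt D)>|\ell|/2$ and $\xi=\alpha\sqrt D=(n+\ell\sqrt D)/2$ is integral. For such $\alpha$,
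\[
|\Nm\alpha|^{-1/2}\,W_\infty(a(\alpha y))\leq\frac{(4\pi ty)^ke^{-4\pi ty}}{t\,\Gamma(k)}.
\]
Integrating over $y$, we find
\[
\int_{\mathbf Y}Fu\ll_N\mu^{O_N(1)}\sum_{\ell\neq0}|\ell|^{-N}\sum_n\frac{|\lambda_\Pi(\xi)|}n\Bigl(\frac nk+\frac kn\Bigr)^{-N}.
\]
Take $N=10$ and apply Lemma \ref{sieve} in dyadic ranges of $n$. The result follows from $|\lambda|\leq\lambda^2+1/4$ and $\sum_{\Nm\fp\leq k}1/\Nm\fp=\log\log k+O(1)$.
\end{proof}

We can now finish the proof. Propositions \ref{period} and \ref{weak} give
\[
\int_{\mathbf Y}Fu\ll\mu^{O(1)}(\log k)^{-1/2+\eps}.
\]
The geometric mean of this and Proposition \ref{cusp} is $\mu^{O(1)}(\log k)^{-5/8+\eps}E^{1/2}$. So by Lemma \ref{lower},
\[
\|\phi\|^{-1}\int_{\mathbf Y}Fu\ll\mu^{O(1)}(\log k)^{-1/8+\eps}.
\]

For the Eisenstein series $\mathbf E_t=\mathbf E(\cdot,1/2+it)$, we apply Proposition \ref{weak} with $r=1$ to both factors $L(\tau,1/2\pm it)$. With Proposition \ref{period}, Lemma \ref{lower} and $E\geq1$, this gives
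\[
\|\phi\|^{-1}\int_{\mathbf Y}F\,\mathbf E_t\ll(1+|t|)^{O(1)}(\log k)^{-1/2+\eps}.
\]

The exponents $O(1)$ in the last two displays are absolute. Apply Parseval's formula to $\int F\Psi$. The constant function gives the main term of Theorem B. The rest is bounded as claimed by these two estimates, Cauchy--Schwarz and Weyl's law. \qed

\end{document}
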